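# Uniqueness in law for the stochastic heat equation with an almost monotone noise coefficient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness in law for the scalar stochastic heat equation with space-time white noise, on the line and on the circle, whenever the noise coefficient is locally monotone up to a factor arbitrarily close to one. Neither a modulus of continuity nor ellipticity is required. In particular, nonnegative solutions with noise $u^p\dot W$ are unique in law for $0<p<1/2$, which answers a question of Burdzy, Mueller and Perkins. Uniqueness in law also holds for every continuous, nowhere vanishing coefficient of linear growth, in analogy with the Stroock–Varadhan theorem. The best previous result in that direction required Hölder continuity and a periodic domain.

## 1. The problem and the result

Let $D$ be $\mathbb R$ or a circle $\mathbb R/\ell\mathbb Z$. Let $p_t(x,y)$ and $P_t$ be the heat kernel and semigroup of $\partial_x^2$ on $D$. Consider

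$$\partial_tu=\partial_x^2u+b(x,u)+\sigma(u)\dot W,\qquad u(0)=f\in C_b(D),\tag{1}$$

where $\dot W$ is space-time white noise. A *drift* $b$ is always continuous, with $\sup_x|b(x,0)|<\infty$ and $|b(x,z)-b(x,z')|\le\Lambda|z-z'|$.

A *solution* is a continuous adapted random field, on some filtered probability space carrying a white noise, such that $\sup_{t\le T,\,x}Eu(t,x)^2<\infty$ for all $T$ and

$$u(t,x)=P_tf(x)+\int_0^t\!\!\int_Dp_{t-s}(x,y)\big[b(y,u(s,y))\,dy\,ds+\sigma(u(s,y))\,W(ds\,dy)\big].\tag{2}$$

For $\sigma$ of linear growth, this includes the usual $C_{\rm tem}$- and $C_{\rm rap}$-valued solutions started from $f$. They satisfy (2) by [18], and the moment bound follows by stopping and Gronwall's lemma. Replacing $\partial_x^2$ by $\frac12\partial_x^2$ amounts to a time change.

### Best previous results

* Mytnik and Perkins [16] proved pathwise uniqueness for Hölder $\sigma$ of exponent greater than $3/4$. The endpoint $3/4$ is treated in [21].
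* Mueller, Mytnik and Perkins [14] showed that uniqueness in law fails among signed solutions for $\sigma(z)=|z|^p$ with $0<p<3/4$.
* For uniformly nondegenerate $\sigma$ on the circle, Han proved uniqueness in law for Hölder exponents above $2/3$ [11], and then for every positive Hölder exponent [12]. Measurable drifts are added in [12] by Girsanov's theorem.
* Duality handles special degenerate coefficients. These include $\sqrt z$, $\sqrt{z(1-z)}$ [17], certain power series [1], and $z^p$ with $1/2<p<1$ (Mytnik [15]).
* For $z^p$ with $p<1/2$ and an immigration term, Burdzy, Mueller and Perkins [3] proved pathwise nonuniqueness of nonnegative solutions. They left uniqueness in law open (Remark 2 after their Theorem 2).

The recent preprint [22] treats well-posedness for density-dependent branching, $\sigma(z)=\sqrt{zG(z)}$. I have not compared its hypotheses on $G$ with those below, and I claim no priority for the branching rates it covers. In that notation, $z^p$ with $p<1/2$ has a rate that blows up at zero.

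### What is new

Call a Borel function $\sigma:\mathbb R\to[0,\infty)$ **almost monotone** if, for every $z_0\in\mathbb R$ and $\kappa>1$, there are an open interval $O\ni z_0$ and a monotone function $m:O\to[0,\infty)$ such that

$$m\le\sigma\le\kappa m\quad\text{on }O.$$

The direction of monotonicity may depend on $z_0$ and $\kappa$.

**Theorem.** *Suppose that $\sigma$ is Borel, has at most linear growth, and $|\sigma|$ is almost monotone. Then any two solutions of (1) have the same law on $C([0,\infty)\times D)$.*

**Corollary.** *On the line and on the circle, with any drift as above, uniqueness in law holds in the following cases.*

1. *Nonnegative solutions with $\sigma(z)=z^p$, for every $0<p\le1$. This includes the equation of [3], where $b(x,z)=\psi(x)$.*
2. *Every continuous, nowhere vanishing $\sigma$ of linear growth.*
3. *Every càdlàg $\sigma$ of linear growth with $|\sigma|$ locally bounded away from zero.*
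4. *Solutions with values in $[0,1]$ and $\sigma(z)=z^p(1-z)^qg(z)$, where $p,q>0$ and $g$ is continuous and positive on $[0,1]$.*

*Proof.* In cases 1 and 4, extend $\sigma$ by zero. In cases 1, 2 and 4, $|\sigma|$ is locally a monotone function times a positive continuous function. In case 3, take $m$ to be a function with a single step at $z_0$. ∎

For continuous $\sigma$, weak existence is classical; see [3, 16, 18] and the references in [12]. I make no existence claim for discontinuous $\sigma$.

The hypothesis cannot be dropped even at one point. The counterexample $|z|^p$ of [14] satisfies it at every $z_0\neq0$. The theorem does not cover systems or general measurable coefficients.

### Method

Birrell and Wehr [2] identify a limiting law for Langevin dynamics as follows. They restrict to a short time window and freeze the coefficients at its start. Conditioning on the past gives a model problem, which they estimate uniformly in the frozen data. They then make this replacement one time at a time.

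Section 5 applies this scheme to (1). On a small space-time box we freeze the drift, and we replace $\sigma$ by its local form near the initial value of $u$.

The model problem in [2] is Gaussian. Ours is not, and we solve it by a new argument. We trap an arbitrary solution, in a convex order, between solutions with smooth coefficients. The two bounds are then forced together by the symmetries

$$u\mapsto u+\delta,\qquad u(t,x)\mapsto u(\lambda^2t,\lambda x).$$

The convex order, and its preservation by lattice systems, are due to Cox, Fleischmann and Greven [5]. Versions for Lipschitz heat equations appear in [4, 13]. Comparing a random coefficient with a Markov one is an idea from one-dimensional diffusions [6, 10]. We prove the versions needed here.

## 2. Equations with random Lipschitz coefficients

Write $\|\cdot\|_k$ for the $L^k(\Omega)$ norm and $\|\cdot\|_{L^1}$ for the spatial $L^1$ norm.

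A *coefficient* is a jointly measurable predictable field $\Sigma(t,x,z)$ that is Lipschitz in $z$ with a deterministic constant. We also require, on each $[0,T]$, that

$$|\Sigma(t,x,z)|\le\Theta(t,x)+K|z|,\qquad \sup_{t\le T,\,x}\|\Theta(t,x)\|_2\le K\tag{3}$$

for some $K$ and some random field $\Theta$.

For coefficients $B$ and $\Sigma$, Picard iteration gives a unique solution of (2) with $B,\Sigma$ in place of $b,\sigma$, among predictable fields with bounded second moments [20]. Denote it by $u[f,B,\Sigma]$. In this section $f$ may be $\mathcal F_0$-measurable, with a deterministic bound $\|f\|_\infty$.

Outside the convergence argument in Lemma 1, **no constant $C$ depends on the Lipschitz constant of $\Sigma$**. In this section, constants depend on $D$ only through a lower bound on its length.

If $|B|,|\Sigma|\le K$, put $Z(t)=u(t)-P_tf$. The Burkholder–Davis–Gundy inequality and standard heat kernel estimates give

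$$Z(0)=0,\qquad\|Z(t,x)-Z(s,y)\|_k\le C_{k,K,T}\big(|t-s|^{1/4}+|x-y|^{1/2}\big)\tag{4}$$

for all $k\ge 1$ and $s,t\le T$. For fixed $f$ and $K$, these solutions therefore have continuous versions whose laws are tight for locally uniform convergence.

### Lattice approximation

We use the usual discretization [7, 9]. Let $I_j=[jh,(j+1)h)$. On a circle, take $h$ dividing $\ell$. On $\mathbb R$, keep only the sites $|j|\le h^{-2}$ and impose zero boundary values. Put $(\Delta_hU)_j=h^{-2}(U_{j+1}-2U_j+U_{j-1})$ and solve the finite system

$$dU_j=(\Delta_hU)_j\,dt+\frac1h\int_{I_j}\big[B(t,y,U_j)\,dy\,dt+\Sigma(t,y,U_j)\,W(dt\,dy)\big],\qquad U_j(0)=\frac1h\int_{I_j}f.$$

Set $u^h(t,x)=U_j(t)$ on $I_j$, and $u^h=0$ on discarded cells. Then $u^h$ satisfies the mild equation with $p_t$ replaced by

$$q^h_t(x,y)=h^{-1}(e^{t\Delta_h})_{ij},\qquad x\in I_i,\ y\in I_j.$$

Standard random walk estimates and the local limit theorem give, for $0<t\le T$,

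$$0\le q_t^h\le Ct^{-1/2},\qquad\int q_t^h(x,y)\,dy\le1,\qquad\lim_{h\to0}\|q_t^h(x,\cdot)-p_t(x,\cdot)\|_{L^1}=0.\tag{5}$$

**Lemma 1.** *For $u=u[f,B,\Sigma]$ and $t\le T$,*

$$\|u(t,x)\|_2+\|u^h(t,x)\|_2\le C_{K,T}(1+\|f\|_\infty).$$

*Moreover, $u^h(t,x)\to u(t,x)$ in $L^2(\Omega)$ for all $t>0$ and $x$.*

*Proof.* The bound follows from (3), (5), the Itô isometry and Gronwall's lemma with kernel $(t-s)^{-1/2}$.

By (5) and dominated convergence, $q^h_s(x,y)-p_s(x,y)\to0$ in both $L^1$ and $L^2$ of $ds\,dy$ on $[0,T]\times D$. In the difference of the mild equations, write

$$q^h\Sigma(u^h)-p\Sigma(u)=(q^h-p)\Sigma(u^h)+p\big(\Sigma(u^h)-\Sigma(u)\big),$$

and do the same for $B$. Then $e_h=E|u^h-u|^2$ satisfies, for each $(t,x)$,

$$e_h(t,x)\le o(1)+C\int_0^t(t-s)^{-1/2}P_{t-s}e_h(s,\cdot)(x)\,ds.$$

The functions $e_h$ are uniformly bounded. By the reverse Fatou lemma, along any sequence $h\to0$ the function $\limsup e_h$ satisfies the same inequality without the term $o(1)$. It vanishes by Gronwall's lemma. ∎

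### Contraction and locality

**Lemma 2.** *Let $u=u[f,B,\Sigma]$, where $B$ is $\Lambda$-Lipschitz in $z$.*

*(a) If $v=u[f',B+\rho,\Sigma]$, where $\rho(t,x)$ is bounded and predictable, then*

$$E|u-v|(t,x)\le e^{\Lambda t}\Big(P_tE|f-f'|(x)+\int_0^tP_{t-s}E|\rho(s,\cdot)|(x)\,ds\Big).$$

*(b) Let $v=u[f',B',\Sigma']$ be defined on the same filtered space, possibly on another spatial domain. Suppose both domains contain $J=[x_0-2a,x_0+2a]$, as an interval or a proper arc. Suppose that the initial data and the noises agree on $J$, and that $(B,\Sigma)=(B',\Sigma')$ on $[0,S]\times J\times\mathbb R$ for a stopping time $S$. Then, for $|x-x_0|\le a$ and $0<t\le T$,*

$$E\big[|u-v|(t,x)\,1_{t<S}\big]\le C_{K,\Lambda,T}\,(1+\|f\|_\infty+\|f'\|_\infty)\,e^{-a/\sqrt t}.$$

*If both domains are the same circle and the agreement holds on the whole circle, the left side is zero.*

*Proof.* Let $U,V$ be the lattice approximations with the same mesh, and put $A_j=U_j-V_j$. Where the noise coefficients agree, $d\langle A_j\rangle$ is at most a constant times $A_j^2\,dt$, so $A_j$ accumulates no local time at zero. Also $\operatorname{sgn}(A_j)(\Delta_hA)_j\le(\Delta_h|A|)_j$. Tanaka's formula gives

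$$d|A_j|\le\Big((\Delta_h|A|)_j+\Lambda|A_j|+\frac1h\int_{I_j}|\rho|\Big)dt+d(\text{martingale}).\tag{6}$$

For (a), take expectations, use the positivity of $e^{t\Delta_h}$, and let $h\to0$.

For (b), put $e_j(s)=E[|A_j(s)|1_{s<S}]$. Call a site interior if $I_j\subset J$. At interior sites, (6) holds with $\rho=0$ up to time $S$. Killing at $S$ only decreases $|A_j|$. Hence, at these sites,

$$e_j(0)=0,\qquad de_j\le(\Delta_he+\Lambda e)_j\,ds.$$

At the two adjacent boundary sites, Lemma 1 gives $e_j\le M:=C(1+\|f\|_\infty+\|f'\|_\infty)$.

Let $\theta=t^{-1/2}$ and $\theta_h=2h^{-2}(\cosh\theta h-1)$. The function

$$\Psi_j(s)=2Me^{(\Lambda+\theta_h)s}e^{-\theta(2a-h)}\cosh\big(\theta(jh-x_0)\big)$$

solves $\Psi'=\Delta_h\Psi+\Lambda\Psi$ and is at least $M$ at the boundary sites. The discrete maximum principle gives $e_j\le\Psi_j$. Since $\theta_h\to1/t$, letting $h\to0$ yields the bound $2Me^{\Lambda t+1}e^{-a/\sqrt t}$.

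On a whole circle there are no boundary sites, so $e=0$. ∎

## 3. Comparison

Let $\mathcal C$ be the class of smooth functions $F$ of finitely many real variables whose derivatives have polynomial growth and which satisfy

$$\partial_i\partial_jF\ge0\qquad\text{for all }i,j,\text{ including }i=j.$$

**Lemma 3.** *Let $f,\psi\in C_b(D)$ and $0\le g\in C_b^\infty(\mathbb R)$ be deterministic. Let $\Sigma\ge0$ be a bounded coefficient. Fix $t>0$ and points $x_1,\dots,x_N$, and put*

$$X_i=u[f,\psi,\Sigma](t,x_i),\qquad Y_i=u[f,\psi,g](t,x_i).$$

*If $\Sigma(s,y,z)\le g(z)$ everywhere, then $EF(X)\le EF(Y)$ for all $F\in\mathcal C$. If $\Sigma\ge g$ everywhere, the reverse inequality holds.*

*Proof.* All moments of the lattice approximations are bounded uniformly in $h$, because the coefficients are bounded. By Lemma 1, it suffices to prove the claim on the lattice. Regard $F$ as a function of all lattice coordinates; it still belongs to $\mathcal C$.

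The lattice system for $g$ is

$$dV_j=\big((\Delta_hV)_j+\psi_j\big)dt+\tilde g(V_j)\,d\beta_j,$$

where $\tilde g=h^{-1/2}g$, the $\psi_j$ are cell averages, and the $\beta_j$ are independent Brownian motions. We first show that $H(s,z)=E_zF(V_s)$ is convex in each coordinate, following [5].

The flow of the drift alone is affine, with the nonnegative matrix $e^{s\Delta_h}$. It therefore preserves $\mathcal C$.

Next let only coordinate $i$ move, according to $d\xi=\tilde g(\xi)\,d\beta$ with $\xi_0=z_i$. For $G\in\mathcal C$, put $\tilde G(z)=EG(z_1,\dots,\xi_s,\dots)$. The derivative of $\xi_s$ with respect to $z_i$ is the positive martingale

$$\mathcal E_s=\exp\Big(\int_0^s\tilde g'(\xi)\,d\beta-\frac12\int_0^s\tilde g'(\xi)^2\,dr\Big).$$

For $j,k\ne i$ we get

$$\partial_j\partial_k\tilde G=E[\partial_j\partial_kG]\ge0,\qquad\partial_i\partial_j\tilde G=E[\mathcal E_s\,\partial_i\partial_jG]\ge0.$$

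By Girsanov's theorem,

$$\partial_i\tilde G(z)=E[\mathcal E_s\,\partial_iG]=E\,\partial_iG(z_1,\dots,\hat\xi_s,\dots),$$

where $d\hat\xi=\tilde g(\hat\xi)\,d\beta+(\tilde g\tilde g')(\hat\xi)\,dr$ and $\hat\xi_0=z_i$. Both $z_i\mapsto\hat\xi_s$ and $z_i\mapsto\partial_iG$ are nondecreasing. So $\partial_i^2\tilde G\ge0$, and $\tilde G\in\mathcal C$.

The semigroup of the noise alone is a composition of these one-coordinate operators, so it preserves $\mathcal C$. The Lie–Trotter scheme that alternates drift and noise converges to $V_s$ in every $L^k$, since the coefficients are globally Lipschitz. Thus $H(s,\cdot)$ is a pointwise limit of members of $\mathcal C$, and it is convex in each coordinate.

Since $g\in C_b^\infty$, the function $H$ solves the backward Kolmogorov equation classically, with polynomially bounded derivatives. Apply Itô's formula to $H(t-s,U_s)$, where $U$ is the lattice system for $\Sigma$:

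$$EF(U_t)-EF(V_t)=\frac1{2h}\sum_jE\int_0^t\partial_j^2H(t-s,U_s)\Big[\frac1h\int_{I_j}\Sigma(s,y,U_j)^2\,dy-g(U_j)^2\Big]ds.$$

As $\partial_j^2H\ge0$, both assertions follow. ∎

We record a consequence. Suppose $\Sigma\le g$, and let $G$ be smooth, with derivatives of polynomial growth and $|\partial_i\partial_jG|\le L$. Both functions $\frac L2(\sum_i z_i)^2\pm G$ lie in $\mathcal C$. Hence

$$|EG(X)-EG(Y)|\le\frac L2\sum_{i,j}E[Y_iY_j-X_iX_j].\tag{7}$$

So two-point functions control the whole law.

## 4. Stability and the two symmetries

In this section and the next, $\sigma\ge0$ is bounded and Borel. Put

$$\underline\sigma_\delta(z)=\inf_{|w-z|<\delta}\sigma(w),\qquad\overline\sigma_\delta(z)=\sup_{|w-z|<\delta}\sigma(w).$$

Let $\mathcal V_\delta(\sigma)$ be the class of all coefficients, on any filtered probability space, such that

$$\underline\sigma_\delta(z)\le\Sigma(t,x,z)\le\overline\sigma_\delta(z)\quad\text{everywhere}.$$

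Let $\sigma_\delta^-$ and $\sigma_\delta^+$ be the convolutions of $\underline\sigma_{2\delta}$ and $\overline\sigma_{2\delta}$ with a smooth probability density supported in $[-\delta,\delta]$. Then $\sigma_\delta^\pm\in C_b^\infty$ and

$$\underline\sigma_{3\delta}\le\sigma_\delta^-\le\underline\sigma_\delta\le\sigma\le\overline\sigma_\delta\le\sigma_\delta^+\le\overline\sigma_{3\delta}.\tag{8}$$

In particular $\sigma_\delta^\pm\in\mathcal V_{3\delta}(\sigma)$.

For a real quantity depending on $\Sigma$, let $\operatorname{osc}_\delta$ denote its supremum minus its infimum over $\mathcal V_\delta(\sigma)$.

**Definition.** The function $\sigma$ is *stable* if

$$\lim_{\delta\to0}\operatorname{osc}_\delta EG(u[f,b,\Sigma])=0$$

for every $D$, every $f\in C_b(D)$, every bounded drift $b$, and every bounded Lipschitz function $G$ of finitely many space-time point values.

It is *2-stable* if, on $D=\mathbb R$, the two-point function

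$$c(\Sigma)=E[u(t,x)u(t,y)],\qquad u=u[f,\psi,\Sigma],$$

satisfies $\operatorname{osc}_\delta c\to0$ for all $f,\psi\in C_b(\mathbb R)$, $t>0$ and $x,y\in\mathbb R$.

By (4), fourth moments are bounded uniformly in $\Sigma$. So stability implies 2-stability, by truncation. We also use the interpolation inequality

$$\|X\|_2\le\|X\|_1^{1/3}\|X\|_4^{2/3}.\tag{9}$$

It shows that solutions whose values are close in $L^1(\Omega)$ have close two-point functions.

**Lemma 4 (translation).** *Every bounded monotone $\sigma\ge0$ is 2-stable.*

*Proof.* Suppose $\sigma$ is nondecreasing, and put $g=\sigma_\delta^-$. By (8), every $\Sigma\in\mathcal V_\delta(\sigma)$ satisfies

$$g(z)\le\Sigma(t,x,z)\le\sigma(z+\delta)\le g(z+4\delta).$$

Lemma 3 with $F=z_1z_2$ gives $c(g)\le c(\Sigma)\le c(g(\cdot+4\delta))$. Now

$$u[f,\psi,g(\cdot+4\delta)]=u[f+4\delta,\psi,g]-4\delta.$$

By Lemma 2(a), this field differs from $u[f,\psi,g]$ by at most $8\delta$ in $L^1(\Omega)$ at each point. By (9), the difference of the two bounds on $c(\Sigma)$ tends to zero.

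For nonincreasing $\sigma$, translate by $-4\delta$. ∎

**Lemma 5 (scaling).** *Suppose that for each $\lambda\in(1,2)$ there is a 2-stable $\mu$ with $\mu\le\sigma\le\sqrt\lambda\,\mu$. Then $\sigma$ is 2-stable.*

*Proof.* Fix $f,\psi,t,x,y$. We claim that

$$\omega(\lambda):=\sup\big\{|c(\sqrt\lambda\,g)-c(g)|:\ g\in C_b^\infty,\ 0\le g\le\sup\sigma\big\}\longrightarrow0\quad\text{as }\lambda\downarrow1.\tag{10}$$

Let $w=u[f(\cdot/\lambda),\lambda^{-2}\psi(\cdot/\lambda),g]$. The field $\lambda^{3/2}\dot W(\lambda^2t,\lambda x)$ is again a white noise. Hence $(t,x)\mapsto w(\lambda^2t,\lambda x)$ has the law of $u[f,\psi,\sqrt\lambda\,g]$.

By (4) and the continuity of $f$,

$$\|w(\lambda^2t,\lambda x)-w(t,x)\|_1\to0.$$

By Lemma 2(a) and dominated convergence,

$$\|w(t,x)-u[f,\psi,g](t,x)\|_1\to0.$$

Both limits are uniform in $g$, and they also hold at $y$. So (9) gives (10).

Now every $\Sigma\in\mathcal V_\delta(\sigma)$ satisfies $\mu_\delta^-\le\Sigma\le\sqrt\lambda\,\mu_\delta^+$. Lemma 3 gives

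$$\operatorname{osc}_\delta c\le c(\sqrt\lambda\,\mu_\delta^+)-c(\mu_\delta^-)\le\omega(\lambda)+c(\mu_\delta^+)-c(\mu_\delta^-).$$

Let $\delta\to0$, using the 2-stability of $\mu$. Then let $\lambda\downarrow1$. ∎

## 5. Freezing on short windows

Call $\sigma$ *eventually constant* if it is constant on $(-\infty,-R]$ and on $[R,\infty)$ for some $R$.

**Proposition 6.** *Let $\sigma\ge0$ be bounded, Borel and eventually constant. Suppose that every point has a neighbourhood on which $\sigma$ agrees with some 2-stable function. Then $\sigma$ is stable.*

*Proof.* Constants are 2-stable. By compactness, there are $r>0$ and a finite family of 2-stable functions such that $\sigma$ agrees with one of them on each interval $[z_0-3r,z_0+3r]$.

Fix a bounded drift $b$. In Steps 1–4, $D$ is a circle of length $\ell$. For a small window length $\tau>0$, put

$$a=\tau^{1/4},\qquad\mathcal K_\tau=\{f:\|f\|_{C^{1/4}(D)}\le\tau^{-1/32}\}.$$

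The Hölder norm includes the supremum norm, so $\mathcal K_\tau$ is compact in $C(D)$.

We write $O(\tau^\infty)$ for a quantity bounded by $C_k\tau^k$ for every $k$. All such bounds are uniform in $f\in\mathcal K_\tau$, in the spatial points, in $\delta<r$ and in $\Sigma$.

**Step 1: two-point functions over one window.** Fix $f\in\mathcal K_\tau$. Freeze the drift by setting $\psi(y)=b(y,f(y))$, and let $X^\Sigma=u[f,\psi,\Sigma]$. We claim that, for all $x,y\in D$,

$$\limsup_{\delta\to0}\ \operatorname{osc}_\delta E\big[X^\Sigma(\tau,x)X^\Sigma(\tau,y)\big]=O(\tau^\infty).\tag{11}$$

Suppose first that $\operatorname{dist}(x,y)>a$. The means do not depend on $\Sigma$. By the Itô isometry, the covariance lies between $0$ and

$$C\int_0^\tau p_{2s}(x,y)\,ds=O(\tau^\infty).$$

This proves (11) in this case.

Now suppose that $\operatorname{dist}(x,y)\le a$. Put $J=[x-2a,x+2a]$ and $z_0=f(x)$. Let $\mu$ be a member of the finite family that agrees with $\sigma$ on $[z_0-3r,z_0+3r]$. Define

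$$S=\inf\Big\{s:\sup_{y'\in J}|X^\Sigma(s,y')-z_0|\ge r\Big\}.$$

For $s\le\tau$ and small $\tau$, we have on $J$

$$|P_sf-z_0|\le C\tau^{-1/32}(a^{1/4}+\tau^{1/8})<r/2.$$

By (4) and Kolmogorov's criterion, the supremum of $|X^\Sigma(s)-P_sf|$ over $[0,\tau]\times D$ has $L^k$ norm at most $C_k\tau^{1/8}$. Therefore $P(S\le\tau)=O(\tau^\infty)$.

We now build a model equation on $\mathbb R$. Extend $f$ and $\psi$ periodically. Extend the noise on $J$ by an independent white noise on $\mathbb R\setminus J$. Choose a Lipschitz function $\chi:\mathbb R\to[0,1]$ equal to $1$ for $|z-z_0|\le r$ and to $0$ for $|z-z_0|\ge2r$. Put

$$\Sigma'(s,y',z)=\chi(z)1_J(y')\,\Sigma(s,y',z)+\big(1-\chi(z)1_J(y')\big)\mu^+_{\delta/3}(z).$$

Then $\Sigma'\in\mathcal V_\delta(\mu)$. Let $X'=u[f,\psi,\Sigma']$ on $\mathbb R$.

On $[0,S]\times J$, the coefficients $\Sigma$ and $\Sigma'$ agree at $z=X^\Sigma$. So $X^\Sigma$ also solves the circle equation whose coefficient is $\Sigma'$ on $[0,S]\times J$ and $\Sigma$ elsewhere. By Lemma 2(b), for $y'\in\{x,y\}$,

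$$\|X^\Sigma(\tau,y')-X'(\tau,y')\|_1\le C\tau^{-1/32}\big(e^{-\tau^{-1/4}}+P(S\le\tau)^{1/2}\big)=O(\tau^\infty).$$

Both fields have $L^4(\Omega)$ norms at most $C\tau^{-1/32}$. By (9), their two-point functions differ by $O(\tau^\infty)$. The oscillation of the two-point function of $X'$ tends to zero with $\delta$, because $\mu$ is 2-stable. This proves (11).

**Step 2: laws over one window.** Let $\mathrm{Lip}_1$ be the set of functions on $C(D)$ that are 1-Lipschitz for the $L^1(D)$ norm. Define

$$Q_t^\delta\Phi(f)=E\Phi\big(u[f,b,\sigma_\delta^+](t)\big).$$

This is a Markov semigroup. By Lemma 2(a), $Q_t^\delta$ multiplies $L^1$-Lipschitz constants by at most $e^{\Lambda t}$. Put

$$\varepsilon_\delta(f)=\sup_{\Sigma\in\mathcal V_\delta(\sigma),\ \Phi\in\mathrm{Lip}_1}\big|E\Phi\big(u[f,b,\Sigma](\tau)\big)-Q^\delta_\tau\Phi(f)\big|.$$

By (4), $\varepsilon_\delta\le C$ on all of $C(D)$. By Lemma 2(a), $\varepsilon_\delta$ is $2e^{\Lambda\tau}$-Lipschitz for the $L^1$ norm. We claim that

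$$\limsup_{\delta\to0}\ \sup_{f\in\mathcal K_\tau}\varepsilon_\delta(f)\le C\tau^{17/16}.\tag{12}$$

By equicontinuity and compactness, it suffices to prove this for each fixed $f\in\mathcal K_\tau$, with $C$ independent of $f$.

Let $u=u[f,b,\Sigma]$. For $s\le\tau$,

$$E|b(y,u(s,y))-\psi(y)|\le\Lambda E|u(s,y)-f(y)|\le C(\tau^{1/8-1/32}+\tau^{1/4})\le C\tau^{1/16}.$$

Apply Lemma 2(a) with $B=\psi$ and $\rho=b(\cdot,u)-\psi$. It gives

$$E\|u(\tau)-X^\Sigma(\tau)\|_{L^1}\le C\tau^{17/16}.$$

The same holds with $\sigma_\delta^+$ in place of $\Sigma$. It remains to compare $X=X^\Sigma(\tau)$ with $Y=X^{\sigma_\delta^+}(\tau)$.

Take $N=\lceil\tau^{-5}\rceil$ equally spaced points $x_i$. Let $\iota:\mathbb R^N\to C(D)$ be piecewise linear interpolation. By (4) and the definition of $\mathcal K_\tau$, replacing $X$ or $Y$ by its interpolant costs at most $C\tau^{-1/32}N^{-1/4}$ in expected $L^1$ norm.

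For $\Phi\in\mathrm{Lip}_1$, the function $G=\Phi\circ\iota$ is $(\ell/N)$-Lipschitz in each coordinate. Let $G_N(z)=EG(z+\zeta/N)$, where $\zeta$ is a standard Gaussian vector in $\mathbb R^N$. Then

$$|G_N-G|\le\ell/N,\qquad|\partial_i\partial_jG_N(z)|=N\big|E[\zeta_j\,\partial_iG(z+\zeta/N)]\big|\le\ell.$$

Since $\Sigma\le\sigma_\delta^+$, inequality (7) applies and gives

$$|E\Phi(X)-E\Phi(Y)|\le C\tau^{-1/32}N^{-1/4}+\frac\ell2\sum_{i,j}E\big[Y(x_i)Y(x_j)-X(x_i)X(x_j)\big].$$

The first term is at most $C\tau^{39/32}$. Both coefficients belong to $\mathcal V_{3\delta}(\sigma)$. So by (11), the supremum of the second term over $\Sigma$ has upper limit $N^2O(\tau^\infty)=O(\tau^\infty)$ as $\delta\to0$. This proves (12).

**Step 3: conditioning on the past.** Let $u=u[f,b,\Sigma]$, with any $f\in C(D)$ and $\Sigma\in\mathcal V_\delta(\sigma)$. We claim that, for $s\ge0$ and $\Phi\in\mathrm{Lip}_1$,

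$$\big|E[\Phi(u(s+\tau))\mid\mathcal F_s]-Q_\tau^\delta\Phi(u(s))\big|\le\varepsilon_\delta(u(s))\quad\text{a.s.}\tag{13}$$

Given $\eta>0$, partition $\Omega$ into countably many $\mathcal F_s$-measurable sets, on each of which $u(s)$ is uniformly within $\eta$ of a deterministic continuous function. Let $A\in\mathcal F_s$ be a subset of one of these sets, with $P(A)>0$.

Under $P(\cdot\mid A)$, the time-shifted noise is a white noise, and the time-shifted coefficient belongs to $\mathcal V_\delta(\sigma)$. By Lemma 2(a), replacing the initial value $u(s)$ by the deterministic function costs at most $C\eta$. Hence

$$\big|E[\Phi(u(s+\tau))-Q_\tau^\delta\Phi(u(s))\mid A]\big|\le E[\varepsilon_\delta(u(s))\mid A]+C\eta.$$

Since $A$ and $\eta$ are arbitrary, (13) follows.

**Step 4: replacing one window at a time.** Suppose first that $f$ is smooth. By (4) and Kolmogorov's criterion, $\|u(s)\|_{C^{1/4}}$ has moments of all orders, uniformly in $s\le T$ and $\Sigma$. So $P(u(s)\notin\mathcal K_\tau)=O(\tau^\infty)$, with constants now depending on $f$ and $T$.

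Fix $s<t\le T$ and $\Phi\in\mathrm{Lip}_1$. Put $\tau=(t-s)/n$, $s_k=s+k\tau$ and $\Phi_k=Q^\delta_{t-s_k}\Phi$. Then

$$E[\Phi(u(t))\mid\mathcal F_s]-Q^\delta_{t-s}\Phi(u(s))=\sum_{k=0}^{n-1}E\big[\Phi_{k+1}(u(s_{k+1}))-Q^\delta_\tau\Phi_{k+1}(u(s_k))\,\big|\,\mathcal F_s\big].$$

Each $\Phi_k$ is $e^{\Lambda T}$-Lipschitz. By (12) and (13),

$$\limsup_{\delta\to0}\ \sup_{\Sigma,\Phi}\big\|E[\Phi(u(t))\mid\mathcal F_s]-Q^\delta_{t-s}\Phi(u(s))\big\|_1\le Cn\tau^{17/16}.$$

The left side does not depend on $n$, so it is zero.

Now take $0<t_1<\dots<t_k$ and bounded $L^1$-Lipschitz functions $F_1,\dots,F_k$. Apply the last conclusion successively, starting from the latest time. Uniformly over $\Sigma\in\mathcal V_\delta(\sigma)$, we obtain

$$E\prod_{i=1}^kF_i(u(t_i))-Q^\delta_{t_1}\Big(F_1\,Q^\delta_{t_2-t_1}\big(F_2\cdots Q^\delta_{t_k-t_{k-1}}F_k\big)\Big)(f)\longrightarrow0.$$

Here we used that the nested functions have supremum norms and Lipschitz constants bounded independently of $\delta$.

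The second term does not depend on $\Sigma$. Thus $\operatorname{osc}_\delta E\prod_iF_i(u(t_i))\to0$. By Lemma 2(a), this extends from smooth $f$ to all $f\in C(D)$.

These products are continuous on path space and determine laws. Take any two sequences $\Sigma_n,\Sigma_n'\in\mathcal V_{\delta_n}(\sigma)$ with $\delta_n\to0$. By tightness, every subsequence has a further subsequence along which both solution laws converge, and the two limits must coincide. This proves stability on every circle.

**Step 5: the line.** Let $G$ depend on finitely many points of $[0,T]\times[-a,a]$, where now $a\ge1$ is large. Multiply $f$ and $b$ by a continuous spatial cutoff with values in $[0,1]$, equal to $1$ on $[-2a,2a]$ and supported in $[-3a,3a]$. Restrict these data, the coefficient $\Sigma$ and the noise to $[-4a,4a)$, viewed as a circle.

By Lemma 2(b) with $S=\infty$, this changes $EG(u)$ by at most $Ce^{-a/\sqrt T}$, with $C$ independent of $a$ and $\Sigma$. Stability on the circle gives

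$$\limsup_{\delta\to0}\operatorname{osc}_\delta EG(u)\le2Ce^{-a/\sqrt T}.$$

Let $a\to\infty$. ∎

## 6. Proof of the theorem

**Proposition 7.** *Every bounded, eventually constant, almost monotone $\sigma$ is stable.*

*Proof.* Fix $\kappa>1$. We first approximate $\sigma$ by a locally monotone function.

By compactness, there are points $c_1<\dots<c_n$ and open intervals

$$O_0\supset(-\infty,c_1],\qquad O_i\supset[c_i,c_{i+1}]\quad(0<i<n),\qquad O_n\supset[c_n,\infty),$$

with monotone functions $m_i$ satisfying $m_i\le\sigma\le\kappa m_i$ on $O_i$. We may take $m_0$ and $m_n$ constant. Choose pairwise disjoint open intervals $N_i$ with $c_i\in N_i\subset O_{i-1}\cap O_i$.

Each $N_i$ contains an interval $[\alpha_i,\beta_i]$, with $\alpha_i<\beta_i$, on which $\sup\sigma\le\kappa^2\inf\sigma$. Indeed, if $m_i$ vanishes somewhere in $N_i$, then by monotonicity it vanishes on a subinterval, and so does $\sigma$. Otherwise, take a small interval around a continuity point of $m_i$.

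Define $m$ as follows, with $\beta_0=-\infty$ and $\alpha_{n+1}=\infty$:

* on $(\beta_i,\alpha_{i+1})$, set $m=m_i$;
* on the closed left half of $[\alpha_i,\beta_i]$, set $m=m_{i-1}(\alpha_i)$;
* on the rest of $[\alpha_i,\beta_i]$, set $m=m_i(\beta_i)$.

Then $m$ is bounded, eventually constant, and monotone near every point. It satisfies $m\le\kappa^2\sigma$ and $\sigma\le\kappa^3m$. Hence $\mu=\kappa^{-2}m$ satisfies

$$\mu\le\sigma\le\kappa^5\mu.$$

Near each point, $\mu$ agrees with a bounded nonnegative monotone function on $\mathbb R$. By Lemma 4 and Proposition 6, $\mu$ is stable, and hence 2-stable.

Since $\kappa>1$ was arbitrary, Lemma 5 shows that $\sigma$ is 2-stable. A second application of Proposition 6 shows that $\sigma$ is stable. ∎

**Proof of the Theorem.** Let $u$ be a solution. Replace $\dot W$ by the white noise $\operatorname{sgn}(\sigma(u))\dot W$, with $\operatorname{sgn}0=1$. We may thus assume $\sigma\ge0$.

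For $R>\|f\|_\infty$, let $\pi_R$ be the projection of $\mathbb R$ onto $[-R,R]$. Put $\mu=\sigma\circ\pi_R$ and $b_R(x,z)=b(x,\pi_Rz)$. The function $\mu$ is bounded, eventually constant and almost monotone. By Proposition 7 it is stable.

For $\delta\le1/3$, define

$$\Sigma_\delta(t,x,z)=\max\Big\{\mu_\delta^-(z),\ \min\big\{\mu(u(t,x)),\ \mu_\delta^+(z)\big\}\Big\}.$$

This field is predictable and Lipschitz in $z$. By (8),

$$\Sigma_\delta\in\mathcal V_{3\delta}(\mu),\qquad\Sigma_\delta(t,x,u(t,x))=\mu(u(t,x)).\tag{14}$$

Let $v=u[f,b_R,\Sigma_\delta]$, driven by the same noise as $u$.

Suppose $D=\mathbb R$. Let $G$ be a bounded Lipschitz function of finitely many point values, and take $T$ and $a$ so large that the points lie in $[0,T]\times[-a,a]$. Put $J=[-2a,2a]$ and

$$S=\inf\Big\{t:\sup_{x\in J}|u(t,x)|\ge R\Big\}.$$

By (14), $u$ solves an equation of the type in Section 2. Its coefficients are $(b_R,\Sigma_\delta)$ on $[0,S]\times J$. Elsewhere they are the $z$-independent fields $b(x,u(t,x))$ and $\sigma(u(t,x))$.

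By linear growth and the moment bound on $u$, the coefficients of both $u$ and $v$ satisfy (3) with $K$ independent of $a$, $R$ and $\delta$. Lemma 2(b) gives

$$|EG(u)-EG(v)|\le Ce^{-a/\sqrt T}+2\|G\|_\infty P(S\le T),$$

with $C$ independent of $a$, $R$ and $\delta$.

Make the same construction for a second solution $\tilde u$, obtaining $\tilde v$ and $\tilde S$. Since $\mu$ is stable, $EG(v)-\tilde EG(\tilde v)\to0$ as $\delta\to0$. Therefore

$$|EG(u)-\tilde EG(\tilde u)|\le Ce^{-a/\sqrt T}+2\|G\|_\infty\big(P(S\le T)+\tilde P(\tilde S\le T)\big).$$

Let $R\to\infty$. Both probabilities tend to zero, because the solutions are continuous on the compact set $[0,T]\times J$. Then let $a\to\infty$. We conclude that $u$ and $\tilde u$ have the same finite-dimensional distributions, and hence the same law.

On a circle, take $J=D$ and use the last assertion of Lemma 2(b). The exponential term is then absent. ∎

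**Remark ($L^2$ initial data).** On a circle, with $b$ and $\sigma$ bounded, the theorem extends to mild solutions started from $f\in L^2(D)$, as considered in [12]. Define $\Sigma_\delta$ without truncation, so that $u=u[f,b,\Sigma_\delta]$. For fixed $\Sigma_\delta$, the solution depends continuously on $f\in L^2$. So Lemma 2(a) extends by approximation and gives, for continuous $f'$,

$$E\|u(t)-u[f',b,\Sigma_\delta](t)\|_{L^1}\le e^{\Lambda t}\|f-f'\|_{L^1}.$$

By (4), the fields $u[f',b,\Sigma_\delta]$ stay in a bounded interval up to time $T$ with probability close to one, uniformly in $\delta$. Modify the coefficient outside that interval with a cutoff, as in Step 1, and apply Proposition 7. This shows that their limiting law as $\delta\to0$ does not depend on $u$. Now let $f'\to f$.
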